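\documentclass[a4paper,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand\tref[1]{Theorem~\ref{thm:#1}}
\newcommand\lref[1]{Lemma~\ref{lem:#1}}
\newcommand\sref[1]{Section~\ref{sec:#1}}
\newcommand\pref[1]{Proposition~\ref{prop:#1}}
\newcommand\oref[1]{Observation~\ref{obs:#1}}
\newcommand\E{{\mathbb E}}

\begin{document}
\begin{frontmatter}
\title{Finding the median needs $9n/4-o(n)$ comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We are to find the median of $n$ numbers by comparing pairs of them.
Bent and John proved in 1985 that $2n-o(n)$ comparisons are needed in the worst case,
and Dor and Zwick raised the constant to about $2+2^{-80}$.
We show that $9n/4-o(n)$ comparisons are needed.
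The proof treats the numbers as balls colored red or blue at random, and lets an adversary
choose the answer whenever two balls of the same color are compared.
We also obtain new lower bounds for all ranks between $n/5$ and $4n/5$ and for approximate medians.
\end{abstract}
\begin{keyword} combinatorial search \sep median \sep lower bound \sep FKG inequality \end{keyword}
\end{frontmatter}

\section{Introduction}
\label{sec:intro}

We study a search problem on $n$ balls that carry distinct hidden numbers.
A query, also called a {\em comparison}, is a pair of balls, and the answer tells which of the two carries the larger number.
All algorithms in this paper are deterministic and adaptive, and their cost is the number of queries in the worst case.
A ball has {\em rank} $t$ if its number is the $t$th largest, and the {\em median} is the ball of rank $\lceil n/2\rceil$.
Let $V_t(n)$ be the smallest cost of an algorithm that finds the ball of rank $t$, and let $M(n)=V_{\lceil n/2\rceil}(n)$.

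Determining the growth of $M(n)$ is a classical problem, see \cite[Section 5.3.3]{Kn} and the survey \cite{Pa}.
The median of medians algorithm of Blum, Floyd, Pratt, Rivest and Tarjan \cite{BFPRT} gave the first linear upper bound.
Sch\"onhage, Paterson and Pippenger \cite{SPP} brought it down to $3n+o(n)$, and Dor and Zwick \cite{DZup} to $2.95n$.
On a random input $3n/2+o(n)$ comparisons are enough on average \cite{FR}.

Lower bounds of about $1.5n$ and $1.75n$ were given in \cite{BFPRT} and \cite{PY}.
Building on the leaf counting method of Fussenegger and Gabow \cite{FG}, Bent and John \cite{BJ} proved that
\begin{equation}\label{eq:BJ}
V_t(n)\ge \bigl(1+h(t/n)\bigr)n-o(n),
\end{equation}
where $h(x)=-x\log_2x-(1-x)\log_2(1-x)$ is the binary entropy function. In particular, $M(n)\ge 2n-o(n)$.
Dor, H\r{a}stad, Ulfberg and Zwick \cite{DHUZ} obtained $2.01227n-o(n)$, but only for {\em pair-forming} algorithms,
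which begin by comparing $\lfloor n/2\rfloor$ disjoint pairs.
For general algorithms Dor and Zwick \cite{DZlow} proved $M(n)\ge(2+\varepsilon)n-o(n)$ with an $\varepsilon$ usually quoted as $2^{-80}$.
To our knowledge this has remained the record, and it has been open whether even the bound of \cite{DHUZ} holds for all algorithms.
Paterson \cite{Pa} conjectured that the right constant is $\log_{4/3}2\approx 2.41$.

Our setting resembles that of Gerbner, Keszegh, P\'alv\"olgyi, Patk\'os, Vizer and Wiener \cite{GKPPVW}.
They identify a median of a $0$-$1$ sequence with a non-minority ball of a red-blue coloring,
and they work with comparisons in which the Adversary may give either answer when the two values are equal.
They show that the median of medians algorithm survives this freedom,
and they obtain their non-adaptive lower bounds by looking at the colorings that are consistent with the answers.
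We use the same freedom against ordinary comparison algorithms.
Our Adversary colors the balls and declares red balls to be larger than blue ones.
It resolves each tie so that the answer reveals as little as possible about the coloring.

Let us fix some notation. The set of balls is $[n]=\{1,\dots,n\}$.
At any moment of an algorithm the answers received so far generate a partial order on $[n]$.
We write $U(z)$ for the set of balls that are at least $z$ in this order, and $L(z)$ for the set of those that are at most $z$; both contain $z$.
A {\em coloring} is a vector $x\in\{0,1\}^n$, where $1$ stands for red and $0$ for blue.
Following \cite{GKPPVW}, we call it {\em legal} if $x_a\ge x_b$ for every answer $a>b$ received so far.

\begin{prop}\label{prop:rank}
Let $z$ be any ball, at any moment of an algorithm.

(i) Among the inputs consistent with the answers, there is one in which $z$ has rank $|U(z)|$ and one in which it has rank $n+1-|L(z)|$.

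(ii) In a legal coloring, if $z$ is red then all of $U(z)$ is red, and if $z$ is blue then all of $L(z)$ is blue.
The coloring whose red set is $U(z)$ and the coloring whose blue set is $L(z)$ are both legal.
\end{prop}

\begin{proof}
The set $U(z)$ is closed upwards and $z$ is its smallest element. Hence some linear extension of the partial order has $U(z)$ on top,
and there $z$ has rank $|U(z)|$. The case of $L(z)$ is symmetric. Part (ii) follows from transitivity.
\end{proof}

Our main result is the following. The constants hidden in the $O(\cdot)$ notation are absolute throughout the paper.

\begin{theorem}\label{thm:median}
$M(n)\ge \frac94n-O(\sqrt n\log n)$.
\end{theorem}

In particular, the bound of \cite{DHUZ} does hold without the restriction to pair-forming algorithms.
We do not determine the constant in $M(n)$: it now lies between $2.25$ and $2.95$, and Paterson's conjecture stays open.

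To state the bound for other ranks, define on $[0,1]$ the function
\begin{equation}\label{eq:f}
f(x)=\min\left\{2x,\ x+\tfrac13,\ \tfrac34,\ \tfrac43-x,\ 2-2x\right\}.
\end{equation}
It is concave and non-negative, and $f(x)=f(1-x)$.

\begin{theorem}\label{thm:rank}
For $1\le t<n$ we have
\[
V_t(n)\ge \bigl(3h(t/n)-f(t/n)\bigr)n-O(\sqrt n\log n).
\]
\end{theorem}

For $1/5\le t/n\le4/5$ the coefficient of $n$ is larger than in \eqref{eq:BJ}.
The proof does not need the rank to be exact, and it also gives the following.

\begin{theorem}\label{thm:approx}
Let $0\le\varepsilon\le1/4$. An algorithm that always finds a ball whose rank differs from $n/2$ by at most $\varepsilon n$
has cost at least $\left(\frac94-3h(\varepsilon)\right)n-O(\sqrt n\log n)$.
\end{theorem}

Several ingredients of the proof have a history.
Hidden partitions into large and small elements underlie the arguments of \cite{FG,BJ}.
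Measuring progress by the partitions that are still possible is the approach of \cite{Pa,DHUZ}.
The FKG inequality was applied to comparison problems by Shepp \cite{Sh}.
Controlling a martingale of posterior probabilities by a concave function is standard in the theory of games with incomplete information \cite{AM}.
What we add is the rule for resolving ties, together with a potential that combines the entropy of the coloring with the red probabilities of the single balls.

In \sref{adv} we describe the Adversary and work out the effect of one answer.
\sref{proofs} contains the proofs of Theorems \ref{thm:median}, \ref{thm:rank} and \ref{thm:approx}.
In \sref{rem} we discuss two-valued inputs, the limits of the method and some open problems.
An elementary inequality in four variables is proved in the Appendix.

\section{The Adversary}
\label{sec:adv}

This section collects the tools for the proofs.
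Fix an algorithm. We may assume that it never compares two balls whose order follows from earlier answers.
Then both answers to each query are consistent with some input, so every sequence of answers is one that the algorithm has to handle.
The Adversary below is randomized. If the expected number of queries against it is at least $K$,
then some sequence of answers has length at least $K$, and so the cost of the algorithm is at least $K$.

\vskip 0.5truecm

\fbox{\textbf{Strategy RC (Random Coloring)}}

\vspace{3mm}

\textbf{Parameter}: a real number $0<\rho<1$.

\vspace{3mm}

\textbf{Hidden data}: a coloring $X$, chosen before the first query, in which the balls are red independently with probability $\rho$.

\vspace{3mm}

\textbf{Query}: a pair $\{a,b\}$ of balls that are incomparable so far.

\vspace{3mm}

\textbf{Description of Strategy RC}

Let $\mu$ be the conditional distribution of $X$ given the answers so far, and put
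\begin{align*}
\alpha&=\mu(X_a=1,X_b=1), & u&=\mu(X_a=1,X_b=0),\\
\beta&=\mu(X_a=0,X_b=0), & v&=\mu(X_a=0,X_b=1).
\end{align*}
If $a$ and $b$ have different colors, the answer is that the red one is larger.
If they have the same color, the answer is $a>b$ with probability
\[
q=\frac{u}{u+v}
\]
and $b>a$ with probability $1-q$, using fresh randomness.

\vskip 0.4truecm

Note that $\mu$, and hence $q$, depends only on the earlier answers and not on $X$ itself.
We write $\mu'$ for the conditional distribution of $X$ after the answer to the current query.
The first observation shows in particular that $q$ is well defined.

\begin{observation}\label{obs:posterior}
At every moment there are positive numbers $Z,\lambda_1,\dots,\lambda_n$ such that
$\mu(x)=Z^{-1}\prod_i\lambda_i^{x_i}$ if $x$ is legal, and $\mu(x)=0$ otherwise.
For every query we have $u,v>0$, and given the earlier answers, the answer is $a>b$ with probability $q$.
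\end{observation}

\begin{proof}
At the start every coloring is legal and we can take $\lambda_i=\rho/(1-\rho)$.
Suppose that $\mu$ has the stated form and $\{a,b\}$ is queried.
The coloring with red set $U(a)$ is legal and $b\notin U(a)$, so $u>0$. In the same way $v>0$, and hence $0<q<1$.
The answer is $a>b$ with probability
\[
u+(\alpha+\beta)q=(u+v)q+(\alpha+\beta)q=q.
\]
By Bayes' rule, after this answer
\begin{equation}\label{eq:bayes}
\mu'(x)=\begin{cases}
\mu(x) & \text{if } x_a=x_b,\\
\mu(x)/q & \text{if } x_a=1,\ x_b=0,\\
0 & \text{if } x_a=0,\ x_b=1.
\end{cases}
\end{equation}
So $\mu'$ has the stated form, with $\lambda_a/q$ and $\lambda_bq$ in place of $\lambda_a$ and $\lambda_b$.
The answer $b>a$ is symmetric.
\end{proof}

We use the following form of the FKG inequality. Here $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum.

\begin{theorem}[Fortuin, Kasteleyn, Ginibre \cite{FKG}]\label{thm:fkg}
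Let $\mu$ be a probability distribution on $\{0,1\}^n$ such that $\mu(x)\mu(y)\le\mu(x\vee y)\mu(x\wedge y)$ for all $x,y$.
Then any two increasing real functions on $\{0,1\}^n$ have non-negative covariance under $\mu$.
\end{theorem}

\begin{observation}\label{obs:fkg}
For every query we have $uv\le\alpha\beta$.
\end{observation}

\begin{proof}
If $x$ and $y$ are legal, then so are $x\vee y$ and $x\wedge y$, and \oref{posterior} gives $\mu(x)\mu(y)=\mu(x\vee y)\mu(x\wedge y)$.
If one of them is not legal, then $\mu(x)\mu(y)=0$.
So \tref{fkg} applies to the functions $x_a$ and $x_b$, and it gives $\alpha\ge(\alpha+u)(\alpha+v)$.
As $\alpha+u+v+\beta=1$, this is the same as $uv\le\alpha\beta$.
\end{proof}

Let $H$ denote Shannon entropy, measured in bits.
Let $p_i=\mu(X_i=1)$ and $p'_i=\mu'(X_i=1)$ be the probabilities that ball $i$ is red before and after the current answer.
In the next observation, expectations are over the current answer, given the earlier ones.

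\begin{observation}\label{obs:step}
For every query the following hold.

(i) $H(\mu)-\E H(\mu')=(u+v)h(q)$.

(ii) $p_a=\alpha+u$ and $p_b=\alpha+v$. After either answer, one of $p'_a,p'_b$ equals $\alpha$ and the other equals $1-\beta$.

(iii) $\E f(p'_i)\le f(p_i)$ for every ball $i$.
\end{observation}

\begin{proof}
Let $Y$ be the current answer, and condition everything on the earlier answers.
The left side of (i) is the mutual information of $X$ and $Y$, which equals $H(Y)-H(Y\mid X)$.
By \oref{posterior}, $H(Y)=h(q)$.
Given $X$, the answer is determined if $X_a\ne X_b$, and it has entropy $h(q)$ otherwise.
Thus $H(Y\mid X)=(\alpha+\beta)h(q)$, and (i) follows.

The first part of (ii) is the definition.
After the answer $a>b$, formula \eqref{eq:bayes} gives $p'_b=\alpha$ and $p'_a=\alpha+u/q=\alpha+u+v=1-\beta$.
After the other answer the roles of $a$ and $b$ are exchanged.

Finally, $\E p'_i=p_i$ and $f$ is concave, so (iii) is Jensen's inequality.
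\end{proof}

\textbf{Remark}: These observations already explain the constant $2$ of Bent and John.
We have $h(q)\le2\sqrt{q(1-q)}$ (see \lref{entropy}), so one answer lowers the expected entropy by at most
$2\sqrt{uv}\le2(\alpha\beta uv)^{1/4}\le1/2$.
For $\rho=1/2$ the entropy starts at $n$, and we will see that its expectation is $o(n)$ when the median is found.

\vskip 0.3truecm

A query yields a full half bit only if $\alpha=u=v=\beta=1/4$.
It then moves the red probabilities of its two balls from $1/2$ to $1/4$ and $3/4$.
These probabilities are martingales, so the algorithm cannot keep bringing them back to $1/2$.
The next lemma measures this effect. Its proof is in the Appendix.

\begin{lemma}\label{lem:main}
Let $\alpha,\beta\ge0$ and $u,v>0$ satisfy $\alpha+u+v+\beta=1$ and $uv\le\alpha\beta$. Then
\begin{equation}\label{eq:main}
3(u+v)\,h\!\left(\frac u{u+v}\right)+f(\alpha)+f(\beta)\le 1+f(\alpha+u)+f(\alpha+v).
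\end{equation}
\end{lemma}

We define the {\em potential} of the current position as
\[
\Phi(\mu)=3H(\mu)-\sum_{i=1}^n f(p_i).
\]

\begin{lemma}\label{lem:drop}
For every query, $\Phi(\mu)-\E\Phi(\mu')\le1$.
\end{lemma}

\begin{proof}
By \oref{step} (i),
\[
\Phi(\mu)-\E\Phi(\mu')=3(u+v)h(q)-\sum_{i=1}^n\bigl(f(p_i)-\E f(p'_i)\bigr).
\]
By (iii), every term of the sum is non-negative, so we get an upper bound by keeping only the terms of $a$ and $b$.
By (ii) and $f(1-\beta)=f(\beta)$, these two terms add up to $f(\alpha+u)+f(\alpha+v)-f(\alpha)-f(\beta)$.
\oref{fkg} allows us to apply \lref{main}, which finishes the proof.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

We derive all three theorems from one lemma, and we repeat each statement before its proof.
The point is that an algorithm which has located a ball of rank about $\rho n$ has learned almost the whole coloring.

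\begin{lemma}\label{lem:end}
Let $0<\rho<1$ and $r\ge0$, and suppose that $\delta=\frac rn+\frac1{2\sqrt n}$ is at most $1/2$.
Suppose that an algorithm always stops with a ball $z$ for which
\[
|U(z)|\ge\rho n-r\qquad\text{and}\qquad |L(z)|\ge(1-\rho)n-r.
\]
Then its cost is at least $\bigl(3h(\rho)-f(\rho)\bigr)n-3nh(\delta)-3$.
\end{lemma}

\begin{proof}
Run the algorithm against Strategy RC with parameter $\rho$.
Let $T$ be the whole sequence of answers, $|T|$ its length, and $\mu_T$ the conditional distribution of $X$ given $T$.
The potential at the start is $\bigl(3h(\rho)-f(\rho)\bigr)n$.
The decision tree is finite, so we can sum \lref{drop} over its inner nodes, each weighted by the probability that it is reached. This gives
\begin{equation}\label{eq:sum}
\E|T|\ge\bigl(3h(\rho)-f(\rho)\bigr)n-\E\Phi(\mu_T).
\end{equation}
As $f\ge0$, we have $\E\Phi(\mu_T)\le3\E H(\mu_T)=3H(X\mid T)$.
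It remains to show that $H(X\mid T)\le1+nh(\delta)$.

Let $R$ be the red set of $X$. Put $G=U(z)$ if $z$ is red, and $G=[n]\setminus L(z)$ if $z$ is blue.
The set $G$ is determined by $T$ and the single bit $X_z$.
The coloring $X$ is legal, so \pref{rank} (ii) applies to it.
If $z$ is red, then $G\subseteq R$ and
\[
|R\triangle G|=|R|-|U(z)|\le|R|-\rho n+r.
\]
If $z$ is blue, then $R\subseteq G$ and
\[
|R\triangle G|=n-|L(z)|-|R|\le\rho n-|R|+r.
\]
The size of $R$ is binomial with mean $\rho n$ and variance at most $n/4$. Hence
\[
\E|R\triangle G|\le r+\E\bigl||R|-\rho n\bigr|\le r+\frac{\sqrt n}2=\delta n.
\]
Given $T$ and $X_z$, the coloring is determined by the indicators of the $n$ events $i\in R\triangle G$. Therefore
\[
H(X\mid T)\le1+H(X\mid T,X_z)\le1+\sum_{i=1}^n h\bigl(\Pr(i\in R\triangle G)\bigr)\le1+nh(\delta),
\]
where the last step uses that $h$ is concave, and increasing on $[0,1/2]$.
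Together with \eqref{eq:sum}, this bounds $\E|T|$, and hence the cost, from below as claimed.
\end{proof}

Note that $n\,h\bigl(\frac1{2\sqrt n}\bigr)=O(\sqrt n\log n)$.

\vspace{3mm}

\noindent
\textbf{\tref{rank}.}
\textit{For $1\le t<n$ we have}
\[
V_t(n)\ge \bigl(3h(t/n)-f(t/n)\bigr)n-O(\sqrt n\log n).
\]

\begin{proof}
When a correct algorithm outputs $z$, this ball has rank $t$ in every input consistent with the answers.
By \pref{rank} (i), $|U(z)|=t$ and $|L(z)|=n+1-t$.
Apply \lref{end} with $\rho=t/n$ and $r=0$.
\end{proof}

To compare this with \eqref{eq:BJ}, we check that $2h(\rho)-f(\rho)>1$ on $[1/5,4/5]$.
The concave function $2h(\rho)-2\rho$ exceeds $1.04$ at $\rho=1/5$ and equals $1$ at $\rho=1/2$.
Since $f(\rho)\le2\rho$, the inequality holds on $[1/5,1/2)$.
It holds at $1/2$ because $f(1/2)=3/4$, and on the rest of the interval by symmetry.

\vspace{3mm}

\noindent
\textbf{\tref{median}.}
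\textit{$M(n)\ge \frac94n-O(\sqrt n\log n)$.}

\begin{proof}
Use \tref{rank} with $t=\lceil n/2\rceil$. Then $h(t/n)=1-O(n^{-2})$ and $f(t/n)\le3/4$.
\end{proof}

\vspace{1mm}

\noindent
\textbf{\tref{approx}.}
\textit{Let $0\le\varepsilon\le1/4$. An algorithm that always finds a ball whose rank differs from $n/2$ by at most $\varepsilon n$
has cost at least $\left(\frac94-3h(\varepsilon)\right)n-O(\sqrt n\log n)$.}

\begin{proof}
We may assume $n\ge4$. By \pref{rank} (i), the output $z$ satisfies $|U(z)|,|L(z)|\ge n/2-\varepsilon n$.
Apply \lref{end} with $\rho=1/2$ and $r=\varepsilon n$.
As $h$ is concave and $h(0)=0$, we have $h(\delta)\le h(\varepsilon)+h\bigl(\frac1{2\sqrt n}\bigr)$, and the bound follows.
\end{proof}

\section{Remarks on two-valued inputs and on the method}
\label{sec:rem}

Let us return to the comparisons of \cite{GKPPVW}, with inputs restricted to two values.
The input is now a coloring $x$, and the answer to a query $\{a,b\}$ is a true statement of the form $x_a\le x_b$ or $x_b\le x_a$.
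The task is to find a {\em non-minority ball}, one whose color appears at least $n/2$ times.
Algorithm MoM2 of \cite{GKPPVW} does this with $O(n)$ queries.
Knowing that there are only two values does not let an algorithm avoid our lower bound.

\begin{prop}
In this model at least $\frac94n-O(\sqrt n\log n)$ queries are needed to find a non-minority ball.
\end{prop}

\begin{proof}
Read the answer $x_b\le x_a$ as $a>b$.
If a queried pair is already comparable, the Adversary answers according to the known order; such queries can be left out.
The other queries are answered by Strategy RC, and all these answers are true for $X$.
At the end, every legal coloring is a possible input, so the output $z$ is a non-minority ball in each of them.
The two colorings in \pref{rank} (ii) show that $|U(z)|,|L(z)|\ge n/2$.
Now \lref{end} applies with $\rho=1/2$ and $r=0$.
\end{proof}

\subsection*{Limits of the potential}

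We do not claim that the function \eqref{eq:f} is the best possible.
However, changing it and the weight of the entropy cannot lead to Paterson's constant.

\begin{prop}
Let $c>0$, and let $g$ be a non-negative concave function on $[0,1]$ with $g(x)=g(1-x)$.
If \lref{main} holds with $c$ and $g$ in place of $3$ and $f$, then $c-g(1/2)\le7/3$.
\end{prop}

\begin{proof}
Put $y=g(1/4)$ and $m=g(1/2)$.
The choice $\alpha=u=v=\beta=1/4$ gives $c/2+2y\le1+2m$.
Next take $\alpha=1/16$, $u=v=3/16$ and $\beta=9/16$.
By concavity $g(1/16)\ge y/4$ and $g(9/16)=g(7/16)\ge y/4+3m/4$, so $3c/8+y/2+3m/4\le1+2y$.
Adding $4/3$ times the second inequality to the first one gives $c-m\le7/3$.
\end{proof}

\subsection*{Open problems}

$\bullet$ Is $M(n)\ge(\log_{4/3}2)n-o(n)$, as Paterson's conjecture would imply?
\tref{fkg}, applied to the uniform distribution on legal colorings, shows that one of the two answers to any query keeps at least $3/4$ of the legal colorings.
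This does not prove the bound, because the surviving colorings may be far from balanced.
Strategy RC avoids the difficulty by fixing a nearly balanced coloring in advance.

\vspace{2mm}

$\bullet$ Can the coefficient in \eqref{eq:BJ} be improved for every fixed ratio $0<t/n<1$?

\vspace{2mm}

$\bullet$ How many comparisons are needed against Strategy RC itself?
Our analysis follows only the entropy and the red probabilities of single balls, and the true answer may be larger than $9n/4$.

\appendix

\section{Proof of \lref{main}}

We first bound the entropy function. Then we give a criterion for the entropy term of \eqref{eq:main} to lie below a linear form,
and finally we apply the criterion to the linear pieces of $f$.

\begin{lemma}\label{lem:entropy}
Let $0\le q\le1$, $d=1-2q$ and $w=\sqrt{1-d^2}=2\sqrt{q(1-q)}$. Then $h(q)\le\frac25w^2+\frac35w\le w$.
\end{lemma}

\begin{proof}
The second inequality holds as $0\le w\le1$. For the first one we use the power series
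\[
h(q)=1-\sum_{k\ge1}a_kd^{2k},\qquad \tfrac25w^2+\tfrac35w=1-\sum_{k\ge1}b_kd^{2k},
\]
which are valid for $|d|\le1$. Their coefficients are
\[
a_k=\frac1{2k(2k-1)\ln2},\qquad b_1=\frac7{10},\qquad b_k=\frac35\cdot\frac{\binom{2k}k}{(2k-1)4^k}\quad(k\ge2).
\]
Substituting $d=1$ shows that $\sum a_k=\sum b_k=1$. We have $a_1>0.72>b_1$.
For $k\ge2$ the ratio $b_k/a_k$ is a positive constant times $k\binom{2k}k4^{-k}$,
which is multiplied by $(2k+1)/(2k)$ when $k$ increases by one.
So there is a $k_0$ such that $a_k\ge b_k$ for $k\le k_0$ and $a_k\le b_k$ for $k>k_0$. It follows that
\[
\sum_{k\ge1}(a_k-b_k)d^{2k}\ge d^{2k_0}\sum_{k\ge1}(a_k-b_k)=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:linear}
Let $A,B,C,D\ge0$ and $0\le\gamma\le9/5$ satisfy $\gamma^2\le AD$ and
\begin{equation}\label{eq:crit}
\frac{B+C}2+\gamma-\frac{(B-C)^2}{8\left(\frac{21}5-\gamma\right)}\ge3.
\end{equation}
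If $\alpha,\beta\ge0$, $u,v>0$ and $uv\le\alpha\beta$, then
\[
3(u+v)\,h\!\left(\frac u{u+v}\right)\le A\alpha+Bu+Cv+D\beta.
\]
\end{lemma}

\begin{proof}
Put $s=u+v$ and $q=u/s$, and let $d$ and $w$ be as in \lref{entropy}.
Then $u=s(1-d)/2$, $v=s(1+d)/2$ and $2\sqrt{uv}=sw$. Hence
\[
A\alpha+D\beta\ge2\sqrt{AD\alpha\beta}\ge2\gamma\sqrt{uv}=\gamma sw,
\qquad
Bu+Cv=s\left(\frac{B+C}2+\frac{C-B}2\,d\right).
\]
So it is enough to prove that $3h(q)-\gamma w\le\frac{B+C}2+\frac{C-B}2d$.
Let $K=\frac{21}5-\gamma$. Using \lref{entropy}, $\gamma\le9/5$ and $w\le1-d^2/2$, we get
\[
3h(q)-\gamma w\le\frac65(1-d^2)+\left(\frac95-\gamma\right)\left(1-\frac{d^2}2\right)=3-\gamma-\frac K2d^2.
\]
Completing the square gives $\frac K2d^2+\frac{C-B}2d\ge-\frac{(B-C)^2}{8K}$, so the required inequality follows from \eqref{eq:crit}.
\end{proof}

\noindent
\textbf{\lref{main}.}
\textit{Let $\alpha,\beta\ge0$ and $u,v>0$ satisfy $\alpha+u+v+\beta=1$ and $uv\le\alpha\beta$. Then}
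\[
3(u+v)\,h\!\left(\frac u{u+v}\right)+f(\alpha)+f(\beta)\le 1+f(\alpha+u)+f(\alpha+v).
\]

\begin{proof}
Denote the five linear functions in \eqref{eq:f} by
\[
\ell_1(x)=2x,\quad \ell_2(x)=x+\tfrac13,\quad \ell_3(x)=\tfrac34,\quad \ell_4(x)=\tfrac43-x,\quad \ell_5(x)=2-2x.
\]
As $f$ is their minimum, it is enough to show for all $1\le i,j\le5$ that
\begin{equation}\label{eq:ij}
3(u+v)\,h\!\left(\frac u{u+v}\right)+f(\alpha)+f(\beta)\le1+\ell_i(\alpha+u)+\ell_j(\alpha+v)
\end{equation}
whenever $\alpha,u,v,\beta$ satisfy the hypotheses.

Two symmetries preserve the hypotheses and the left side of \eqref{eq:ij}.
Exchanging $u$ and $v$ exchanges $i$ and $j$.
Exchanging $\alpha$ with $\beta$ and $u$ with $v$ at the same time replaces $(i,j)$ by $(6-i,6-j)$, because $\ell_i(1-x)=\ell_{6-i}(x)$.
So we may assume that $i\le j$ and $i+j\le6$, which leaves nine cases.

In each case we use $f(\alpha)\le2\alpha$ and $f(\beta)\le m(\beta)$, where $m$ is the convex combination of $\ell_1,\ell_2,\ell_3$ given in the table below.
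Since $\alpha+u+v+\beta=1$, we can write
\[
1+\ell_i(\alpha+u)+\ell_j(\alpha+v)-2\alpha-m(\beta)=A\alpha+Bu+Cv+D\beta,
\]
where
\begin{align*}
A&=\ell_i(1)+\ell_j(1)-m(0)-1, & B&=\ell_i(1)+\ell_j(0)-m(0)+1,\\
C&=\ell_i(0)+\ell_j(1)-m(0)+1, & D&=\ell_i(0)+\ell_j(0)-m(1)+1.
\end{align*}
The table lists these coefficients and a number $\gamma\le1$ with $\gamma^2\le AD$.
Its last column is the left side of \eqref{eq:crit}; the three entries equal to $3$ are exact, and the others are rounded down.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|cccc|c|c}
(i,j) & m & A & B & C & D & \gamma & \text{left side of \eqref{eq:crit}}\\ \hline
(1,1) & \ell_3 & \frac94 & \frac94 & \frac94 & \frac14 & \frac34 & 3\\
(1,2) & \ell_3 & \frac{19}{12} & \frac{31}{12} & \frac{19}{12} & \frac7{12} & 0.96 & 3.004\\
(1,3) & \ell_2 & \frac{17}{12} & \frac{41}{12} & \frac{17}{12} & \frac5{12} & \frac34 & 3.021\\
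(1,4) & \ell_2 & 1 & 4 & 1 & 1 & 1 & 3.148\\
(1,5) & \ell_1 & 1 & 5 & 1 & 1 & 1 & 3.375\\
(2,2) & \ell_2 & \frac43 & \frac73 & \frac73 & \frac13 & \frac23 & 3\\
(2,3) & \frac25\ell_1+\frac35\ell_2 & \frac{53}{60} & \frac{173}{60} & \frac{113}{60} & \frac{29}{60} & 0.653 & 3.001\\
(2,4) & \ell_1 & \frac23 & \frac{11}3 & \frac53 & \frac23 & \frac23 & 3.191\\
(3,3) & \ell_1 & \frac12 & \frac52 & \frac52 & \frac12 & \frac12 & 3
\end{array}
\]
Thus \lref{linear} applies in all nine cases, and it gives \eqref{eq:ij}.
\end{proof}

\end{document}
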